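# The Charalambous–Evans–Miller conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** A nonzero module of finite length over a polynomial ring in $n$ variables has total Betti number at least $2^n$, with equality only for complete intersections. A conjecture going back to Charalambous, Evans and Miller (1990) predicts that every other module has total Betti number at least $\frac32\cdot 2^n$. We disprove it over every field of characteristic different from 2. In characteristic zero, no constant greater than 1 can replace $\frac32$, even for standard graded Artinian algebras. We also prove a new lower bound for the excess over $2^n$, and deduce the Buchsbaum–Eisenbud–Horrocks conjecture for all Gorenstein ideals of codimension five when 2 is invertible.

## 1. Introduction

Let $M\neq0$ be a module of finite length over a regular local ring of dimension $n$, or a graded one over $S=k[x_1,\dots,x_n]$. Write $\beta_i(M)=\dim_k\operatorname{Tor}_i(M,k)$ and $\beta(M)=\sum_i\beta_i(M)$. We call $M$ a complete intersection if it is the quotient of the ring by a regular sequence. Two long-standing conjectures describe how small the Betti numbers can be.

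**BEH** (Buchsbaum–Eisenbud [BE], Horrocks [Ha]). $\beta_i(M)\ge\binom ni$ for all $i$.

**CEM** (Charalambous–Evans–Miller [CEM]). If $M$ is not a complete intersection, then $\beta(M)\ge 2^n+2^{n-1}$.

The second was first posed as a question. They are the two "Main Conjectures" of Boocher, Huang and Wolf [BHW], who record both as open for $n\ge5$. See [BG] for a survey.

### Previous results

Both conjectures hold for $n\le4$ (see [CEM]) and for $\mathbb Z^n$-graded modules [Ch, CE]. Brun and Römer [BR] extended the multigraded binomial bounds beyond finite length. The central problem has been whether the multigraded bounds survive without the multigrading.

Walker [W] proved that $\beta(M)\ge2^n$, with equality only for complete intersections. The case of characteristic 2 is due to VandeBogert and Walker [VW]. CEM, with $n$ replaced by the codimension, is also known for:

- monomial ideals [BS];
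- graded modules of small regularity [BW];
- Koszul almost complete intersections [Ma];
- Gorenstein algebras of codimension 5 or 6 with pure resolutions [BHW].

The paper [BHW] also proves BEH for Gorenstein algebras of codimension 5 with pure resolutions.

### New results

**Theorem A.** *CEM is false over every field $k$ of characteristic different from 2. More precisely, give $S=k[x_1,\dots,x_n]$ its standard grading.*

1. *Let $\operatorname{char}k=0$. For every $n\ge8$ there is a non-cyclic graded $S$-module $M$ of finite length with*
$$\beta(M)<\Big(1+\frac{21}{n}\Big)2^n.$$
*For every $n\ge36$ there is one with $\beta(M)<2^n+2^{n-1}$.*

2. *Let $\operatorname{char}k=0$. For every $n\ge5$ there is a graded Artinian non-Gorenstein algebra $S/I$ with*
$$\beta(S/I)<\Big(1+\frac4{\sqrt n}\Big)2^n.$$
*These algebras satisfy $\beta_i(S/I)\le(1+o(1))\binom ni$ as $n\to\infty$ and $i/n\to\frac12$. For every $n\ge41$ there is such an algebra with $\beta(S/I)<2^n+2^{n-1}$.*

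3. *Let $\operatorname{char}k=p>2$ and $\eta>0$. For all large $n$ there are such modules with $\beta<(1+4/p^2+\eta)2^n$, and such algebras with $\beta<(1+2/p+\eta)2^n$.*

The examples are explicit. For instance, let $S=\mathbb Q[a_1,\dots,a_{20},b_1,\dots,b_{20},t]$ and $\sigma=\prod_j a_jb_j$, and set
$$I=\big(a_j^2,\ \ b_j^2,\ \ b_jt^{38},\ \ a_jt^{38}-\sigma/b_j\ :\ 1\le j\le20\big)+(t^{76}).$$
Then $\beta(S/I)<1.49\cdot2^{41}$. So the theorem for monomial ideals fails as soon as binomials are allowed.

**Corollary.** *In characteristic zero, the ratios $\beta(S/I)/2^n$, taken over all $n$ and all graded Artinian quotients $S/I\neq 0$, form a dense subset of $[1,\infty)$.*

Although there is no multiplicative gap above $2^n$, there is an additive one. Walker's theorem and parity give $\beta(M)\ge2^n+2$ when $M$ is not a complete intersection. We improve this as follows.

**Theorem B.** *Let $Q$ be a regular local ring of dimension $n\ge5$ in which 2 is invertible, and let $M\ne0$ have finite length. If $\beta_1-\beta_0\ge n$ and $\beta_{n-1}-\beta_n\ge n$, then*
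$$\beta(M)\ge2^n+2\beta_0+2\beta_n.$$

The two differences are always at least $n-1$. If one equals $n-1$, then $M$ or its dual is resolved by a Buchsbaum–Rim complex, so its Betti numbers are known.

**Theorem C.** *Let $Q$ be a regular local ring of dimension 5 in which 2 is invertible, and let $M\neq0$ have finite length. Then*
$$\beta_2+\beta_3\ge20,\qquad\beta_2\ge9,\qquad\beta_3\ge9,$$
*and $\beta_2\ge10$ if $M$ is cyclic. In particular, BEH holds for $M$ whenever $M\cong\operatorname{Ext}^5_Q(M,Q)$.*

Localizing at a minimal prime, we obtain BEH for every Gorenstein ideal of codimension five in a regular local ring containing $\frac12$. No grading or purity is needed.

We do not settle BEH in general. Nor do we settle CEM in characteristic 2 or for $5\le n\le35$.

### The idea

Iyengar and Walker [IW] used a Lefschetz element of an exterior algebra to construct free complexes of total rank $O(2^n/\sqrt n)$. These complexes have homology $k$ in two adjacent degrees, so they are not resolutions.

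We cancel the unwanted homology against the socle of a complete intersection. The result is a module whose Betti numbers are bounded by those of one Koszul complex plus those of the small complex. In a second construction, the socle and the generator of a single complete intersection each cancel one homology group. This squares the error term. Both constructions are carried out directly on Koszul homology.

This method cannot work in characteristic 2, where complexes of small rank do not exist [V]. Theorems B and C refine Walker's argument [W].

## 2. Preliminaries

For a finite set $X$ of variables, let $\Lambda$ be the exterior algebra on symbols $e_v$, $v\in X$. Let $\iota_v$ be contraction with the dual basis vector of $e_v$. For a $k[X]$-module $N$, we compute $\operatorname{Tor}(N):=\operatorname{Tor}^{k[X]}(N,k)$ as the homology of the Koszul complex
$$N\otimes_k\Lambda,\qquad d=\sum_{v\in X}v\otimes\iota_v .$$
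In particular $\operatorname{Tor}(k)=\Lambda$.

We use two standard operations on graded modules of finite length.

- **Standardizing.** If the variables $v$ have positive degrees $d_v$, extend scalars along $v\mapsto v^{d_v}$. This free extension produces a module over a standard graded polynomial ring with the same Betti numbers.
- **Adding a variable.** Tensoring over $k$ with $k[x]/(x^2)$ increases $n$ by one and multiplies $\sum\beta_it^i$ by $1+t$. It preserves $\beta/2^n$ and the first and last Betti numbers.

On the exterior algebra $\Lambda$ of the $2m$ variables $a_1,\dots,a_m,b_1,\dots,b_m$, define
$$L=\sum_{j=1}^m\iota_{a_j}\iota_{b_j},\qquad \varepsilon_m=\frac{\dim\ker L+\dim\operatorname{coker}L}{4^m}=2-\frac{2\operatorname{rank}L}{4^m}.$$

**Lemma 2.1.**

1. *If $\operatorname{char}k=0$, every map $L:\Lambda^i\to\Lambda^{i-2}$ has maximal rank, and*
$$\varepsilon_m=4^{-m}\binom{2m+2}{m+1}<\frac4{\sqrt{\pi(m+1)}}.$$
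2. *If $\operatorname{char}k=p>0$, then $\varepsilon_m\to2/p$ as $m\to\infty$.*

*Proof.* (1) Up to sign, $L$ is the transpose of multiplication by a symplectic form. The rank statement and the formula are therefore [IW, Proposition 2.1], a form of the hard Lefschetz theorem. The inequality is the standard bound $\binom{2j}j<4^j/\sqrt{\pi j}$.

(2) Write $\Lambda=W^{\otimes m}$ with $\dim W=4$. Then $L=\sum T_j$, where the operators $T_j=\iota_{a_j}\iota_{b_j}$ commute and have square zero. Thus $\Lambda$ is a tensor power of a module over the Hopf algebra $H=k[L]/(L^p)$, in which $L$ is primitive.

On $W^{\otimes(p-1)}$ we have $L^{p-1}=(p-1)!\,T_1\cdots T_{p-1}\ne0$. So this module has a summand isomorphic to $H$. The tensor product of a free $H$-module with any $H$-module is free. Hence $\Lambda$ is the direct sum of a free module and a module of dimension at most
$$4^m\,(1-p/4^{p-1})^{\lfloor m/(p-1)\rfloor}=o(4^m).$$
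On a free module, the kernel and the cokernel of $L$ each have $1/p$ of the total dimension. ∎

## 3. The algebras

Fix $m\ge2$. Let $S_0=k[a_1,\dots,a_m,b_1,\dots,b_m]$, and put
$$R=S_0/(a_j^2,b_j^2: 1\le j\le m),\qquad\sigma=\prod_ja_jb_j,\qquad\bar R=R/(\sigma).$$
For a variable $v$ write $v^*=\sigma/v$. In $R$ we have $vv^*=\sigma$, and every other variable kills $v^*$. So each $v^*$ lies in the socle of $\bar R$.

Extend the $S_0$-module $\bar R$ to $A=\bar R\oplus kw$ by the rules
$$a_jw=b_j^*,\qquad b_jw=0 .$$
Any product of two variables kills $w$. Hence the actions of the variables commute, and $A$ is an $S_0$-module.

The map $A\to A$ given by $r+\lambda w\mapsto rw$, for $r\in\bar R$ and $\lambda\in k$, is well defined for the same reason. It is $S_0$-linear because $b_j^*w=0$, as $\deg b_j^*\ge2$. Let a new variable, also called $w$, act by this map. Then $A$ is generated by $1$ over $S_0[w]$, and
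$$A=S_0[w]\big/\big(a_j^2,\ b_j^2,\ b_jw,\ a_jw-b_j^*,\ w^2\ :\ 1\le j\le m\big).$$
Indeed, these relations hold in $A$. They imply $\sigma=b_jb_j^*=0$, so the ring on the right is spanned by $\bar R$ and $w$.

The algebra $A$ is graded, with $\deg a_j=\deg b_j=1$ and $\deg w=2m-2$. Its socle contains the $2m$ elements $v^*$, so it is not Gorenstein.

**Proposition 3.1.** *Over the polynomial ring $S_0[w]$ in $2m+1$ variables,*
$$\beta(A)\le(1+\varepsilon_m)\,2^{2m+1}.$$

*Proof.* We first work over $S_0$. The exact sequences
$$0\to\bar R\to A\to k\to0,\qquad0\to k\sigma\to R\to\bar R\to0$$
have connecting maps
$$\delta:\Lambda^i\to\operatorname{Tor}_{i-1}(\bar R),\qquad \delta':\operatorname{Tor}_{i-1}(\bar R)\to\Lambda^{i-2}.$$
For $\xi\in\Lambda^i$, the class $\delta(\xi)$ is represented by
$$d(w\otimes\xi)=\sum_jb_j^*\otimes\iota_{a_j}\xi .$$
Lift this cycle to $R\otimes\Lambda$ and apply $d$. The result is $\sigma\otimes\sum_j\iota_{b_j}\iota_{a_j}\xi$. Hence $\delta'\delta=-L$. So the rank of $\delta$ on $\Lambda^i$ is at least $\rho_i:=\operatorname{rank}(L|_{\Lambda^i})$.

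Since $R$ is a complete intersection, the second sequence gives $\beta_i(\bar R)\le\binom{2m}i+\binom{2m}{i-1}$. The first sequence then gives
$$\beta_i^{S_0}(A)\le\binom{2m}i+\left[\binom{2m}i-\rho_i\right]+\left[\binom{2m}{i-1}-\rho_{i+1}\right].\tag{3.1}$$
Summing over all $i$, we obtain
$$\beta^{S_0}(A)\le3\cdot4^m-2\operatorname{rank}L=(1+\varepsilon_m)4^m.$$

The Koszul complex of $A$ over $S_0[w]$ is the mapping cone of $w$ acting on its Koszul complex over $S_0$. Therefore
$$\beta_i^{S_0[w]}(A)\le\beta_i^{S_0}(A)+\beta_{i-1}^{S_0}(A),\tag{3.2}$$
and the proposition follows. ∎

## 4. The modules

Fix $m\ge2$, and take $4m$ variables $a_j,b_j,y_j,z_j$, for $1\le j\le m$. Let $V$ be the set of the $3m$ variables $a_j,b_j,y_j$. In this section,
$$R=k[a,b,y,z]\big/\big((v^2:v\in V)+(z_1,\dots,z_m)\big),\qquad\sigma=\prod_{v\in V}v .$$
For a squarefree monomial $u$ in $V$, put $u^*=\sigma/u$.

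Let $\mathfrak n$ be the maximal ideal of $R$, and let $G_0=\mathfrak n/(\sigma)$. This module has a basis of classes $[u]$, where $u\ne1,\sigma$ runs over the squarefree monomials in $V$. Set
$$G=G_0\oplus kc\oplus kc'.$$
Each variable acts on $G$ by the sum of the terms listed for it below. The indices $j,l$ run from $1$ to $m$, and all unlisted terms are zero.

- **Type 0.** $\ v:[u]\mapsto[vu]$ for $v\in V$, the usual action on $G_0$.
- **Type 1.** $\ a_j:[b_j]\mapsto c$; $\quad z_l:[y_l]\mapsto c'$; $\quad z_l:c\mapsto[y_l^*]$; $\quad b_j:c'\mapsto[a_j^*]$.
- **Type 2.** $\ z_l:[b_j]\mapsto[(a_jy_l)^*]$; $\quad z_l:[b_jy_l]\mapsto[a_j^*]$.

For example, $a_j\cdot[b_j]=[a_jb_j]+c$.

**Lemma 4.1.** *These operators commute. They make $G$ a non-cyclic graded module of finite length, where $\deg v=1$ for $v\in V$ and $\deg z_l=3m-3$.*

*Proof.* The variables in $V$ kill $c$ and every $[a_j^*]$. Hence the composite of $v,v'\in V$, in either order, sends $[u]$ to $[vv'u]$ and kills $c$ and $c'$.

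The image of $z_l$ lies in the span of $c'$ and of monomials of degree at least $3m-2\ge4$. So $z_jz_l=0$ for all $j,l$.

For the remaining pairs, the two composites both have the following nonzero values on the basis, and no others.

| Pair | Nonzero values of either composite |
|---|---|
| $z_l,\ a_j$ | $[b_j]\mapsto[y_l^*]$ |
| $z_l,\ b_j$ | $[y_l]\mapsto[a_j^*]$ |
| $z_l,\ y_l$ | $[b_j]\mapsto[a_j^*]$ for every $j$ |
| $z_l,\ y_j$ with $j\ne l$ | none |

All the operators are homogeneous if we set $\deg[u]=\deg u$, $\deg c=2$ and $\deg c'=3m-2$. The lowest graded piece of $G$ has dimension $3m$, so $G$ is not cyclic. ∎

**Proposition 4.2.** $\beta(G)\le(1+\varepsilon_m^2)\,2^{4m}$.

*Proof.* Let $\Lambda$ be the exterior algebra on all $4m$ variables, and put $N=\dim\Lambda=2^{4m}$. Define a weight grading on $G\otimes\Lambda$ by
$$\operatorname{wt}[u]=0,\quad\operatorname{wt}c=1,\quad\operatorname{wt}c'=-1,\quad\operatorname{wt}e_{z_l}=-2,\quad\operatorname{wt}e_v=0\ \ (v\in V).$$
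The Koszul differential is $d=d_0+d_1+d_2$. Here $d_s$ consists of the terms of type $s$, and it raises weight by exactly $s$.

Consider the spectral sequence of the finite filtration by weight. Its first page is the homology of $d_0$:
$$E_1=\operatorname{Tor}(G_0)\oplus(c\otimes\Lambda)\oplus(c'\otimes\Lambda).$$
The module $G_0$ is obtained from the complete intersection $R$ by removing two copies of $k$. Hence $\beta(G_0)\le3N$ and $\dim E_1\le5N$.

The differential on $E_1$ is induced by $d_1$. It has two components,
$$\alpha:\operatorname{Tor}(G_0)\to\Lambda\oplus\Lambda,\qquad\gamma:\Lambda\oplus\Lambda\to\operatorname{Tor}(G_0).$$
Therefore
$$\beta(G)\le\dim E_2\le5N-2(\operatorname{rank}\alpha+\operatorname{rank}\gamma).\tag{4.1}$$

Put $L=\sum_j\iota_{a_j}\iota_{b_j}$ and $L'=\sum_l\iota_{z_l}\iota_{y_l}$. For $\xi\in\Lambda$, the element $\sum_{v\in V}[v]\otimes\iota_v\xi$ is a $d_0$-cycle. The map $\alpha$ sends its class to $(L\xi,L'\xi)$.

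Next, $\gamma(\xi,\xi')$ is the class of
$$\sum_l[y_l^*]\otimes\iota_{z_l}\xi+\sum_j[a_j^*]\otimes\iota_{b_j}\xi'.$$
The connecting map of $0\to k\sigma\to\mathfrak n\to G_0\to0$ sends this class to $-L'\xi+L\xi'$.

So $\operatorname{rank}\alpha+\operatorname{rank}\gamma$ is at least the sum of the ranks of the two maps in the complex
$$0\to\Lambda\xrightarrow{\ \xi\,\mapsto\,(L\xi,\,L'\xi)\ }\Lambda\oplus\Lambda\xrightarrow{\ (\xi,\xi')\,\mapsto\,-L'\xi+L\xi'\ }\Lambda\to0 .$$
The operators $L$ and $L'$ involve disjoint sets of $2m$ variables. This complex is therefore the tensor product of two two-term complexes, each with total homology of dimension $\varepsilon_m4^m$. By the Künneth formula, its total homology has dimension $\varepsilon_m^2N$. Twice the sum of the two ranks is thus $4N-\varepsilon_m^2N$. Substituting in (4.1) gives $\beta(G)\le(1+\varepsilon_m^2)N$. ∎

### Proof of Theorem A

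In each case we standardize the grading and add variables as needed.

(1) Apply Proposition 4.2 with $m=\lfloor n/4\rfloor$. Since $m+1>n/4$, Lemma 2.1 gives $\varepsilon_m^2<64/(\pi n)<21/n$. For the second assertion take $m=9$. Then $\varepsilon_9^2<\frac12$, because
$$\binom{20}{10}^2=34\,134\,779\,536<34\,359\,738\,368=2^{35}.$$

(2) Apply Proposition 3.1 with $m=\lfloor(n-1)/2\rfloor$. Since $m+1\ge n/2$, we get $\varepsilon_m<4/\sqrt n$.

By Lemma 2.1, $\rho_i=\min\{\binom{2m}i,\binom{2m}{i-2}\}$. When $i/m\to1$, the ratios of neighboring binomial coefficients tend to 1. So both brackets in (3.1) are $o\big(\binom{2m}i\big)$. Now (3.2) and Pascal's rule give the bound on $\beta_i$.

For the last assertion take $m=20$. Then $\varepsilon_{20}<\frac12$, because
$$\binom{42}{21}=538\,257\,874\,440<549\,755\,813\,888=2^{39}.$$

(3) Use the same two propositions together with Lemma 2.1(2). Since $4/p^2\le4/9<1/2$, CEM fails in every odd characteristic. ∎

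*Proof of the Corollary.* By [W], all the ratios are at least 1, and those in Theorem A(2) are strictly greater than 1. The latter tend to 1. Ratios multiply under tensor products of algebras over $k$. The positive powers of a sequence tending to 1 from above are dense in $[1,\infty)$. ∎

**Remark 4.3.** The module $G$ is defined over $\mathbb Z[X]$, where $X$ is the set of $4m$ variables, and it is filtered by copies of $\mathbb Z[X]/(X)$. Send $X$ to a system of parameters of any Cohen–Macaulay local ring of dimension $4m$. The higher Tor modules of this base change vanish. We obtain a module of finite length and finite projective dimension whose Betti numbers are those of $G$ over the residue field. So the counterexamples also exist over local rings, including those of mixed characteristic.

## 5. A lower bound for the gap

Let $Q$ be a regular local ring of dimension $n$ containing $\frac12$. Let $M\neq 0$ have finite length $\ell$ and minimal free resolution $(F,d)$. Put $r_i=\operatorname{rank}d_i$, so that $\beta_i=r_i+r_{i+1}$.

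For a free complex $C$, let $\tau(x\otimes y)=(-1)^{|x||y|}y\otimes x$ on $C\otimes C$. Denote its $+1$ and $-1$ eigencomplexes by $\operatorname{Sym}^2C$ and $\operatorname{Alt}^2C$. Write $\chi$ for the alternating sum of the lengths of homology. We use the Adams operation identity underlying Walker's proof [W], which goes back to Gillet and Soulé [GS]:
$$\chi(\operatorname{Sym}^2F)-\chi(\operatorname{Alt}^2F)=2^n\ell.\tag{5.1}$$

Let $g_i$ and $e_i$ be the lengths of the eigenspaces of $\tau$ on $H_i(F\otimes F)$ for the eigenvalues $(-1)^i$ and $(-1)^{i+1}$, respectively. Let $u_i$ be the length of the image of $d_i\otimes M$. Since $F\otimes F\to F\otimes M$ is a quasi-isomorphism,
$$g_i+e_i=\beta_i\ell-u_i-u_{i+1}.$$
Identity (5.1) says that $\sum(g_i-e_i)=2^n\ell$. Combining these equations gives
$$\big(\beta(M)-2^n\big)\ell=2\sum_ie_i+2\sum_iu_i.\tag{5.2}$$

**Lemma 5.1.** *If $\beta_1-\beta_0\ge n$, then $e_0+e_1+e_2+u_1+u_2\ge\beta_0\ell$.*

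*Proof.* Let $D=\operatorname{Sym}^2(F_{\le1})$. This is the complex
$$\textstyle\bigwedge^2F_1\to F_1\otimes F_0\to\operatorname{Sym}^2F_0,$$
and $H_0(D)=\operatorname{Sym}^2M$ has length $g_0$.

*Step 1: $H_1(D)$ has length $e_1+e_2+u_2$.* The quotient $(\operatorname{Sym}^2F)/D$ begins in degree 2. Its homology in that degree is $\operatorname{coker}(d_3\otimes M)$, which has length $g_2+e_2+u_2$. We obtain an exact sequence
$$H_2(\operatorname{Sym}^2F)\to\operatorname{coker}(d_3\otimes M)\to H_1(D)\to H_1(\operatorname{Sym}^2F)\to0.$$
The first map is injective, because it is the composite
$$H_2(\operatorname{Sym}^2F)\subseteq H_2(F\otimes F)\cong H_2(F\otimes M)\subseteq\operatorname{coker}(d_3\otimes M).$$
The first and last terms of the sequence have lengths $g_2$ and $e_1$. This proves Step 1.

*Step 2: $H_1(D)$ has length at least $g_0$.* We follow the argument of Hayasaka and Hyry [HH, §3]. Let $Y$ be a generic $\beta_0\times\beta_1$ matrix, let $B=Q[Y]_{(\mathfrak m,Y)}$, and let $N=\operatorname{Sym}^2(\operatorname{coker}Y)$.

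The generalized Koszul complex $\mathcal C^2(Y)$ is a free resolution of $N$ [Ei, Theorem A2.10]. Its part in degrees at most 2 specializes to $D$ under $Y\mapsto d_1$. The module $N$ is supported on the zero set of the maximal minors of $Y$. That set has codimension $\beta_1-\beta_0+1>n$, so $\dim N<\beta_0\beta_1$.

The $\beta_0\beta_1$ entries of $Y-d_1$ form a regular sequence in $B$ with quotient $Q$. Let $h_i$ be the length of the Koszul homology $H_i(Y-d_1;N)=\operatorname{Tor}^B_i(N,Q)$. These lengths are finite, with $h_0=g_0$ and $h_1=\operatorname{length}H_1(D)$.

We apply two theorems of Serre on Koszul homology [Se, Chapter IV and Appendix II]. First, $\sum_i(-1)^ih_i=0$, because the sequence has more than $\dim N$ elements. Second, the partial Euler characteristic $\sum_{i\ge2}(-1)^ih_i$ is nonnegative. Hence $h_1\ge h_0$, which proves Step 2.

The two steps give $e_1+e_2+u_2\ge g_0=\beta_0\ell-e_0-u_1$. ∎

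*Proof of Theorem B.* The complex $F'=\Sigma^n\operatorname{Hom}(F,Q)$ minimally resolves $M'=\operatorname{Ext}^n(M,Q)$, which is the Matlis dual of $M$. Use primes for its invariants.

The complex $F'\otimes M'$ is the shifted Matlis dual of $F\otimes M$, so $u'_i=u_{n+1-i}$. By local duality, $H_i(F'\otimes F')$ is the Matlis dual of $H_{n-i}(F\otimes F)$. Shifting both tensor factors by $n$ multiplies $\tau$ by $(-1)^n$, so $e_i'=e_{n-i}$.

Lemma 5.1 applied to $M'$ therefore gives
$$e_n+e_{n-1}+e_{n-2}+u_n+u_{n-1}\ge\beta_n\ell.$$
For $n\ge5$, none of these terms occurs in the inequality of Lemma 5.1 for $M$. Add the two inequalities and use (5.2). ∎

Since $\beta(M)=2\sum r_i$, $r_1=\beta_0$ and $r_n=\beta_n$, the conclusion of Theorem B can be written as
$$r_2+r_3+\dots+r_{n-1}\ge2^{n-1}.\tag{5.3}$$

## 6. Dimension five

Keep the notation of §5, with $n=5$. Let $U$ be the punctured spectrum of $Q$. We have $H^0(U,\mathcal O)=Q$ and $H^j(U,\mathcal O)=0$ for $1\le j\le3$. For a vector bundle $\mathcal G$ on $U$ and $1\le j\le3$, let $h^j(\mathcal G)$ be the length of $H^j(U,\mathcal G)$. By local duality this length is finite, and
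$$h^j(\mathcal G)=h^{4-j}(\mathcal G^*).\tag{6.1}$$

Let $\mathcal Z$ be the vector bundle on $U$ associated with $\operatorname{im}d_3$. It has rank $r_3$ and trivial determinant. The truncation $P=F_{\le2}$ restricts on $U$ to a right resolution of $\mathcal Z$ by free sheaves. Likewise $\operatorname{Alt}^2P$ restricts to a right resolution of $\bigwedge^2\mathcal Z$. Hence
$$h^1(\mathcal Z)=h^3(\mathcal Z)=0,\qquad H^j(U,\textstyle\bigwedge^2\mathcal Z)\cong H_{4-j}(\operatorname{Alt}^2P)\quad(0\le j\le3).\tag{6.2}$$

**Lemma 6.1.** $h^1(\bigwedge^2\mathcal Z)+h^3(\bigwedge^2\mathcal Z)\ge(16-r_3)\ell$.

*Proof.* Let $T=F/P$. The sequence $0\to P\to F\to T\to0$ splits in each degree. It therefore gives an exact sequence of complexes
$$0\to\operatorname{Alt}^2P\to\operatorname{Alt}^2F\to F\otimes T\to\operatorname{Sym}^2T\to0.$$
Let $C$ be the cone of the middle map. Its homology has finite length.

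Since $\chi(F\otimes F)=0$, identity (5.1) gives $\chi(\operatorname{Alt}^2F)=-16\ell$. Also $\chi(F\otimes T)=\chi(M\otimes T)=-r_3\ell$. Hence $\chi(C)=(16-r_3)\ell$.

There is a long exact sequence
$$\cdots\to H_{i-1}(\operatorname{Alt}^2P)\to H_i(C)\to H_i(\operatorname{Sym}^2T)\to H_{i-2}(\operatorname{Alt}^2P)\to\cdots.$$
The complex $\operatorname{Alt}^2P$ lies in degrees $0$ to $4$. The complex $\operatorname{Sym}^2T$ lies in degrees $6$ to $10$, and on $U$ it is exact except in degree 6. By the acyclicity lemma, it is a shifted free resolution of $H_6(\operatorname{Sym}^2T)$. That module has projective dimension at most 4, so it has no nonzero submodule of finite length.

It follows that $H_i(C)=0$ for $i\ge6$. The only even homology modules of $C$ that can be nonzero are thus
$$H_2(C)=H_1(\operatorname{Alt}^2P),\qquad H_4(C)=H_3(\operatorname{Alt}^2P).$$
Their lengths add up to at least $\chi(C)$. Now apply (6.2). ∎

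**Lemma 6.2.** *We have $r_3\ge4$. If $M$ is cyclic and $r_3=4$, then $r_2\ge6$.*

*Proof.* If $r_3\le3$, then $\bigwedge^2\mathcal Z$ is $0$, $\mathcal O$ or $\mathcal Z^*$. In each case its $h^1$ and $h^3$ vanish, by (6.1) and (6.2). This contradicts Lemma 6.1.

If $r_3=4$, then $\bigwedge^2\mathcal Z$ is self-dual. So (6.1) and Lemma 6.1 give $h^3(\bigwedge^2\mathcal Z)\ge6\ell$. The complexes $\operatorname{Alt}^2P$ and $\operatorname{Alt}^2F$ agree in degrees at most 2. Hence, for $M=Q/I$,
$$6\ell\le\operatorname{length}H_1(\operatorname{Alt}^2F)\le\operatorname{length}\operatorname{Tor}_1(M,M)=\operatorname{length}(I/I^2)\le\beta_1\ell .$$
Suppose $\beta_1\le6$. Then $I/I^2$ is free of rank 6 over $Q/I$. By the Ferrand–Vasconcelos theorem [BH, Theorem 2.2.8], $I$ is then generated by a regular sequence of length 6. This is impossible in dimension 5. So $r_2=\beta_1-1\ge6$. ∎

*Proof of Theorem C.* The maximal minors of $d_1$ generate an ideal of height 5, and this height is at most $\beta_1-\beta_0+1$. So $r_2\ge4$, and dually $r_4\ge4$. In particular $\beta_1,\beta_4\ge5$.

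If $r_2=4$, then $F$ is the Buchsbaum–Rim complex of $d_1$ [Ei, Theorem A2.10]. In that case
$$\beta_2=\binom{\beta_0+4}3\ge10,\qquad\beta_3=\beta_0\binom{\beta_0+4}2\ge10 .$$
The case $r_4=4$ is dual.

Now suppose $r_2,r_4\ge5$. Lemma 6.2 gives $\beta_2=r_2+r_3\ge9$ and $\beta_3=r_3+r_4\ge9$. It also gives $\beta_2\ge10$ when $M$ is cyclic. By (5.3),
$$\beta_2+\beta_3=(r_2+r_3+r_4)+r_3\ge16+4=20 .$$
Finally, if $M\cong\operatorname{Ext}^5(M,Q)$, then $\beta_2=\beta_3$, so both are at least 10. ∎
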